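\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\p{\partial}
\def\N{\mathcal N}
\def\Q{\mathcal Q}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fe{\mathfrak e}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\pair}[1]{\langle #1 \rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

\title[Gel'fand's problem with a rough density]{Gel'fand's inverse problem with a rough density: recovering the metric without unique continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study waves on a smooth Riemannian manifold that carries an unknown rough density and an unknown potential. The density is bounded above and below and has $\sigma>1/2$ derivatives in $L^2$. The potential is non-negative and locally integrable. We prove that measurements of duration $2T$ on an arbitrary open set determine the $T$-neighborhood of that set up to an isometry. No convexity or non-trapping condition is imposed. Unique continuation is not available for such coefficients. In its place we prove a Carleman estimate that holds on a subspace of small codimension. The estimate yields a Weyl law for the states reachable from the measurement set, and the leading coefficient of this law is the volume of the domain of influence.
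\end{abstract}

\maketitle

\section{Introduction and main results}

Acoustic pressure in a medium with sound speed $c$ and mass density $\varrho$ obeys the equation
\begin{equation}\label{acoustic}
\p_t^2u-c^2\varrho\operatorname{div}(\varrho^{-1}\nabla u)=f
\quad\text{in }(0,\infty)\times\R^n .
\end{equation}
Suppose that we can place sources and receivers in an open set $V$ for a finite time. If both coefficients are smooth, then the boundary control method recovers $c$ at all the points from which a wave has time to return. The method depends on the unique continuation principle, and so it needs regularity of $\varrho$, although travel times do not involve $\varrho$ at all. We ask whether the geometry of the medium is still determined when the other coefficients are too rough for unique continuation theorems.

We pose the question on a smooth, complete and connected Riemannian manifold $(M,g)$ without boundary, of dimension $n\ge2$. Let $\mu>0$ and $q$ satisfy
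\begin{equation}\label{hyp}
\mu,\ \mu^{-1}\in L^\infty_{loc}(M),\qquad
\mu\in H^\sigma_{loc}(M)\ \text{for some }\sigma>\tfrac12,\qquad
0\le q\in L^1_{loc}(M).
\end{equation}
For a locally bounded $\mu$, the Sobolev condition holds if $\mu\in C^\alpha_{loc}$ with $\alpha>1/2$, or if $\mu\in W^{1,p}_{loc}$ with $p>1$. Let $H$ be the self-adjoint operator on $L^2(M;\mu\,dV_g)$ given by the closure of the form
\[
Q(u)=\int_M\big(|\nabla u|_g^2+q|u|^2\big)\mu\,dV_g,\qquad u\in C_0^\infty(M).
\]
We denote by $u^f$ the solution of
\[
\p_t^2u+Hu=f,\qquad u|_{t=0}=\p_tu|_{t=0}=0.
\]
Equation (\ref{acoustic}) is the case $g=c^{-2}dx^2$, $\mu=c^{n-2}/\varrho$, $q=0$. For a non-empty, open and relatively compact set $V\subset M$, the measurements are described by
\[
\Lambda_{2T}:f\mapsto u^f|_{(0,2T)\times V},\qquad f\in L^2((0,2T)\times V).
\]
We write $d$ for the distance, $B(x,r)$ for the open balls and $\vol$ for the volume of $(M,g)$, and we set
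\[
M(V,T):=\{x\in M;\ d(x,V)<T\}.
\]

\begin{theorem}\label{thm_main}
Let $(M_j,g_j,\mu_j,q_j)$, $j=1,2$, satisfy (\ref{hyp}). Suppose that the two manifolds contain a common set $V$ as above, on which $g_1=g_2$ and $\mu_1=\mu_2$. If their operators $\Lambda_{2T}$ coincide, then there is a Riemannian isometry
\[
J:(M_1(V,T),g_1)\to(M_2(V,T),g_2)
\]
that is the identity on $V$.
\end{theorem}

By the finite speed of propagation, the data carry no information on the medium outside $M(V,T)$, so the time is optimal. For equation (\ref{acoustic}), the map $J$ is conformal and hence analytic. Each component of $M_1(V,T)$ meets $V$, and so $J$ is the identity. Thus a smooth sound speed is determined on $M(V,T)$ as a function.

The proof goes through volumes. In section \ref{sec_direct} we reduce to the case that $M$ is closed, and we assume this in the next two theorems. Let $x_1,\dots,x_k\in V$, and let $0<\epsilon<r_i<T$ and $B(x_i,\epsilon)\subset V$ for all $i$. Let $\mathcal R$ be the closed linear span of the states
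\begin{equation}\label{states}
\cos(t\sqrt H)f,\qquad f\in L^2(B(x_i,\epsilon)),\quad |t|<r_i-\epsilon,\quad i=1,\dots,k.
\end{equation}
They are supported in the domain of influence
\[
\Omega:=B(x_1,r_1)\cup\dots\cup B(x_k,r_k).
\]
For smooth coefficients we have the approximate controllability $\mathcal R=L^2(\Omega)$. Under (\ref{hyp}) we show that the two spaces have the same size at high frequencies. To measure the size, we fix a real and even $\gamma\in C_0^\infty(-1,1)$, $\gamma\ne0$, and put
\begin{gather*}
G(\omega):=\int\gamma(t)\cos(t\omega)\,dt,\qquad G_\lambda:=G(\sqrt H/\lambda),
\\
c_G:=(2\pi)^{-n}\int_{\R^n}G(|\xi|)^2d\xi .
\end{gather*}
The orthogonal projection on a closed subspace $\mathcal E$ is denoted by $\Pi_{\mathcal E}$, and the Hilbert--Schmidt norm by $\norm{\cdot}_{HS}$.

\begin{theorem}\label{thm_weyl}
We have
\[
\lim_{\lambda\to\infty}\lambda^{-n}\norm{G_\lambda\Pi_{\mathcal R}}_{HS}^2=c_G\vol(\Omega).
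\]
\end{theorem}

The left-hand side can be computed from the data. The theorem rests on the following substitute for unique continuation.

\begin{theorem}\label{thm_uc}
Let $\N$ be the space of those $u\in L^2(M)$ for which $\cos(t\sqrt H)u$ vanishes on $(-T,T)\times V$. Then for each compact $K\subset M(V,T)$,
\[
\norm{1_KG_\lambda\Pi_\N}_{HS}^2=o(\lambda^n),\qquad\lambda\to\infty.
\]
\end{theorem}

Unique continuation would say that every $u\in\N$ vanishes on $K$. Theorem \ref{thm_uc} allows exceptions, but too few to change the leading term of a Weyl law.

Our results concern the metric only. We do not determine $\mu$ or $q$, and we do not claim that the exponent $1/2$ is optimal. For $n\ge3$, the class (\ref{hyp}) reaches below the threshold of uniqueness in Calder\'on's problem: according to the recent preprint \cite{Sharp}, static measurements do not determine a uniformly elliptic scalar conductivity in $W^{1,p}$ when $p<2$.

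For smooth coefficients, Gel'fand's problem was solved by Belishev \cite{Be} and by Belishev and Kurylev \cite{BK}, with the unique continuation theorem of Tataru \cite{Ta}. See \cite{KKL} for an exposition and \cite{HLOS} for interior data on complete manifolds. Metrics in the Zygmund class $C^2_*$ are treated in \cite{AKKLT}, and piecewise smooth media in \cite{KK}.

The closest earlier work known to us is that of Honda and Lu \cite{HL}. They recover both the metric and the measure of a compact $\mathrm{RCD}(K,N)$ space from the local heat kernel, provided that the metric and the density are locally Lipschitz on a weakly convex open set of full measure. They point out that the Lipschitz regularity is dictated by unique continuation. In Theorem \ref{thm_main} the density may be discontinuous, while the metric is smooth. Their Problem B, on general RCD spaces, is not solved here.

All these results use unique continuation for waves. We know of no such theorem under (\ref{hyp}). For the static equation with a scalar H\"older coefficient, Jeznach \cite{Je} proves unique continuation when the exponent exceeds $2/3$. The size of the lower order terms alone cannot give it in our class. Indeed, for $n\ge3$ there are counterexamples with gradient potentials in $L^p$, $p<n$, and with potentials of no fixed sign in $L^p$, $p<n/2$, see \cite{KN,KT}.

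Several ingredients of the proof come from earlier work. Volumes of domains of influence were used as intermediate data by Oksanen \cite{Ok} and by de Hoop, Kepley and Oksanen \cite{HKO}, who compute them by means of approximate controllability. The Gaussian transform in time that we use goes back to Robbiano \cite{Ro}. The propagation argument is modelled on \cite{Ta}, and the frequency parameter is lowered at each step as in \cite{BKL,LL}. The complex analytic step in Lemma \ref{lem_local} is a version of the argument for Kashiwara's watermelon theorem, see \cite{Sj}. The norm in the appendix is related to those of Haberman and Tataru \cite{HT}, and the exceptional modes are counted as in the Birman--Schwinger bound.

\section{The metric from the volume data}\label{sec_metric}

The following geometric step is a variant of the reconstruction from distance functions, see \cite{KKL,HLOS,Ok}.

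\begin{proposition}\label{prop_metric}
Let $(M_j,g_j)$, $j=1,2$, be closed, connected and contain a common open set $V$ on which $g_1=g_2$. Suppose that each finite union of balls $B(x,r)$, $x\in V$, $0<r<T$, has the same volume in both manifolds. Then the conclusion of Theorem \ref{thm_main} holds.
\end{proposition}

\begin{proof}
For $z\in M_j$, let $R_j(z)$ be the function $x\mapsto\min(d_j(x,z),T)$ on $V$. Let $z\in M_1(V,T)$, let $\delta>0$, and let $x_1,\dots,x_k\in V$ with $d_1(x_1,z)<T$. Consider a neighborhood of $z$ of the form
\[
E=\{z';\ r_i^-\le d_1(x_i,z')<r_i^+,\ i=1,\dots,k\},
\]
where the numbers $r_i^\pm<T$ are within $\delta$ of $R_1(z)(x_i)$. The upper bound is omitted when $R_1(z)(x_i)=T$. As $E\subset B(x_1,r_1^+)$, the inclusion-exclusion formula expresses $\vol(E)$ through volumes of finite unions of balls. Hence the same inequalities define a set of positive volume in $M_2$. By compactness, there is $z'\in M_2$ such that $R_2(z')=R_1(z)$. In particular, $z'\in M_2(V,T)$.

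The point $z'$ is unique. Indeed, write $R=R_1(z)$. The cut locus of $z'$ has measure zero, so for almost all $x$ in the non-empty open set $\{R<T\}$ we have
\begin{equation}\label{exp}
z'=\exp^{g_2}_x(-R(x)\nabla R(x)).
\end{equation}
We put $Jz:=z'$. By symmetry, $J$ is a bijection onto $M_2(V,T)$. It is continuous by compactness and uniqueness, and it fixes the points of $V$.

Let $z_0\in M_1(V,T)$. Choose $x_0\in V$ with $0<d_1(x_0,z_0)<T$ outside the cut loci of $z_0$ and $Jz_0$. For $(x,z)$ near $(x_0,z_0)$ we have
\[
d_1(x,z)=d_2(x,Jz),
\]
and the two distance functions are smooth near these pairs. By (\ref{exp}), $J$ is smooth near $z_0$. Differentiating in $z$, we see that $J^*$ takes the differential of $d_2(x,\cdot)$ at $Jz_0$ to a unit covector. As $x$ varies near $x_0$, these differentials fill an open subset of the unit sphere in $T^*_{Jz_0}M_2$. Two quadratic forms that agree on an open cone are equal. Thus $dJ$ is an isometry at $z_0$.
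\end{proof}

\section{The direct problem}\label{sec_direct}

All $L^2$ norms on $M$ are taken with respect to $\mu\,dV_g$. For a bounded real Lipschitz function $\psi$ we have
\[
\operatorname{Re}Q(u,e^{2\psi}u)\ge-\norm{\nabla\psi}_\infty^2\norm{e^\psi u}^2 .
\]
This gives the Davies--Gaffney estimate, which is equivalent to the finite speed of propagation \cite{CS}:
\begin{equation}\label{speed}
\supp\big(\cos(t\sqrt H)u\big)\subset\{x;\ d(x,\supp u)\le|t|\}.
\end{equation}

Take a compact connected smooth domain whose interior contains the closure of $M(V,3T)$, and embed it in its double. Outside $M(V,3T)$, cut $\mu$ off to $1$ and $q$ to $0$, and extend $g$ smoothly. By (\ref{speed}) and the uniqueness of weak solutions, this changes neither $\Lambda_{2T}$ nor $M(V,T)$. So we assume from now on that $M$ is closed. We also take $\sigma\le1$.

The form domain is now $\{u\in H^1(M);\ q^{1/2}u\in L^2\}$, as is seen by truncation and mollification. There is an orthonormal basis of eigenfunctions, $H\phi_j=\omega_j^2\phi_j$ with $\omega_j\ge0$.

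\begin{lemma}\label{lem_weyl}
Let $E\subset M$ be measurable, and let $F$ be continuous and rapidly decreasing on $[0,\infty)$. Then
\[
\lim_{\lambda\to\infty}\lambda^{-n}\norm{1_EF(\sqrt H/\lambda)}_{HS}^2
=(2\pi)^{-n}\vol(E)\int_{\R^n}|F(|\xi|)|^2d\xi .
\]
\end{lemma}

\begin{proof}
By Karamata's Tauberian theorem, it suffices to show that
\[
\kappa_t:=(4\pi t)^{n/2}\mu\sum_je^{-t\omega_j^2}|\phi_j|^2
\]
tends to $1$ weak-$*$ in $L^\infty(M)$ as $t\to0$.

We use two known facts. First, $e^{-tH}$ is sub-Markovian and $Q$ satisfies the Nash inequality, so $\kappa_t\le C$ for $t\le1$, see \cite[Sec. 2.4]{Da}. Second, the leading term of the Weyl law is valid for uniformly elliptic forms with bounded measurable coefficients and weight \cite{BS}. For $q=0$ this says that $\int\kappa_t\,dV_g\to\vol(M)$. A non-negative $q$ can only increase the eigenvalues. Hence every weak-$*$ limit point $\kappa$ satisfies $\int\kappa\,dV_g\le\vol(M)$, and it remains to show that $\kappa\ge1$.

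Let $\chi\ne0$ be a real smooth function supported in a chart. Write $w=\mu|g|^{1/2}$ and $m_0=\int\chi^2w\,dx$, and let $\bar g^{jk}$ be the average of $g^{jk}$ with respect to $\chi^2w\,dx$. For $\psi_\xi=\chi e^{i\xi\cdot x}$, Jensen's inequality gives
\[
\pair{e^{-tH}\psi_\xi,\psi_\xi}\ge m_0\exp\big(-t\bar g^{jk}\xi_j\xi_k-tQ(\chi)/m_0\big).
\]
We integrate in $\xi$, apply Plancherel's formula to each $\chi w\phi_j$, and let $t\to0$. The result is
\[
m_0^{-1}\int\kappa|g|^{1/2}\chi^2w\,dx\ge\det(\bar g^{jk})^{-1/2}.
\]
Shrinking $\chi$ to a Lebesgue point of $w$ and $\kappa w$, we get $\kappa\ge1$ almost everywhere.
\end{proof}

\section{Recovery of the volumes}\label{sec_volumes}

Here we derive Theorems \ref{thm_weyl} and \ref{thm_main} from Theorem \ref{thm_uc}.

\begin{proof}[Proof of Theorem \ref{thm_weyl}]
By (\ref{speed}) we have $\mathcal R\subset L^2(\Omega)$. Let $\Pi:=1_\Omega-\Pi_{\mathcal R}$. Then
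\[
\norm{G_\lambda\Pi_{\mathcal R}}_{HS}^2=\norm{1_\Omega G_\lambda}_{HS}^2-\norm{G_\lambda\Pi}_{HS}^2 .
\]
In view of Lemma \ref{lem_weyl}, we must show that the last term is $o(\lambda^n)$.

A function $u$ in the range of $\Pi$ is orthogonal to the states (\ref{states}). So $\cos(t\sqrt H)u$ vanishes on $B(x_i,\epsilon)$ for $|t|<r_i-\epsilon$. A compact set $K\subset\Omega$ is a union of compact sets $K_i\subset B(x_i,r_i)$. We apply Theorem \ref{thm_uc} to each $K_i$, with $B(x_i,\epsilon)$ and $r_i-\epsilon$ in place of $V$ and $T$. This gives $\norm{1_KG_\lambda\Pi}_{HS}^2=o(\lambda^n)$.

Let $\Omega_\delta$ be the $\delta$-neighborhood of $\Omega$. By (\ref{speed}), the range of $G_\lambda\Pi$ lies in $L^2(\Omega_\delta)$ when $\lambda>1/\delta$. Hence
\[
\limsup_{\lambda\to\infty}\lambda^{-n}\norm{G_\lambda\Pi}_{HS}^2
\le\lim_{\lambda\to\infty}\lambda^{-n}\norm{1_{\Omega_\delta\setminus K}G_\lambda}_{HS}^2
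=c_G\vol(\Omega_\delta\setminus K).
\]
Distance spheres have measure zero, so the right-hand side can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
If $f$ is independent of time, then $\p_t^2u^f=\cos(t\sqrt H)f$. So $\Lambda_{2T}$ determines the operators
\begin{equation}\label{cos_data}
1_V\cos(t\sqrt H)1_V,\qquad|t|<2T.
\end{equation}
Let $e$ and $e'$ be states of the form (\ref{states}), where $\epsilon$ is so small that the balls $B(x_i,\epsilon)$ are the same in both manifolds. The operator $G_\lambda^2$ is a superposition of the operators $\cos(t\sqrt H)$, $|t|\le2/\lambda$. By the product formula for cosines, the operators (\ref{cos_data}) determine $\pair{e,e'}$ and $\pair{G_\lambda^2e,e'}$ as soon as $\max r_i+1/\lambda<T$.

Thus the data determine the compression of $G_\lambda^2$ to $\mathcal R$ up to unitary equivalence. Its trace is $\norm{G_\lambda\Pi_{\mathcal R}}_{HS}^2$. By Theorem \ref{thm_weyl}, the volume of $\Omega$ is the same in both manifolds, and Proposition \ref{prop_metric} applies.
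\end{proof}

\section{Continuation outside a small subspace}\label{sec_uc}

This section contains the proof of Theorem \ref{thm_uc}. We say that an estimate with a parameter $\lambda$ holds \emph{for most $u$} if, for all large $\lambda$, it holds for the unit vectors $u$ of a linear subspace of $\N$ whose codimension in $\N$ is $o(\lambda^n)$. Finitely many such estimates hold simultaneously for most $u$. We may also replace $\lambda$ by a fixed multiple of it.

For $u\in\N$ with $\norm u=1$ and $z=t+is\in\C$, we define
\begin{align}\label{def_U}
U_\lambda(z)&:=\cos(z\sqrt H)e^{-H/2\lambda}u
\\\nonumber
&\phantom{:}=\Big(\frac\lambda{2\pi}\Big)^{1/2}\int_\R e^{-\lambda(z-t')^2/2}\cos(t'\sqrt H)u\,dt'.
\end{align}
This is an entire function with values in the form domain, and
\begin{equation}\label{trivial}
\norm{U_\lambda(t+is)}\le e^{\lambda s^2/2}.
\end{equation}

\begin{definition}
A point $(t_0,x_0)\in\R\times M$ is \emph{silent} if there is $\delta>0$ such that, for most $u$,
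\[
\norm{U_\lambda(z)}_{L^2(B(x_0,\delta))}\le e^{-\delta\lambda},\qquad z\in\C,\ |z-t_0|<\delta.
\]
\end{definition}

The silent points form an open set. By (\ref{def_U}), this set contains $(-T,T)\times V$.

For fixed $t_0$, the function $v(s,x)=U_\lambda(t_0+is)(x)$ solves the elliptic equation $(-\p_s^2+H)v=0$ on $\R\times M$. We equip $\R\times M$ with the metric $ds^2+g$ and denote the corresponding form by
\[
\fa(v,\varphi):=\int\big(\nabla v\cdot\nabla\bar\varphi+qv\bar\varphi\big)\mu\,ds\,dV_g .
\]
A \emph{test function} is a function $\varphi\in H^1_{loc}$ with $q^{1/2}\varphi\in L^2_{loc}$. For a ball $B\subset\R\times M$, let $\Q_B$ be the space of test functions supported in $\overline B$. A real smooth function $\Phi$ is a \emph{Carleman weight at $y_0$} if $\nabla\Phi(y_0)\ne0$ and, at $y_0$,
\begin{equation}\label{weight}
\Hess\Phi(\nu,\nu)+\Hess\Phi(\zeta,\zeta)>0
\end{equation}
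for $\nu=\nabla\Phi/|\nabla\Phi|$ and all unit vectors $\zeta\perp\nu$. The next estimate is proved in the appendix.

\begin{proposition}\label{prop_carleman}
Let $\Phi$ be a Carleman weight at $y_0$. There are a ball $B$ centered at $y_0$, a constant $C$ and, for large $\lambda$, subspaces $\mathcal K_\lambda\subset\Q_B$ of codimension at most
\[
C\lambda^{n+1-2\sigma}\log\lambda
\]
with the following property. If $v\in\mathcal K_\lambda$ and $\Gamma\ge0$ satisfy
\[
|\fa(v,\varphi)|\le\Gamma\,\norm{e^{-\lambda\Phi}(|\nabla\varphi|+\lambda|\varphi|)}_{L^2(B)}
\]
for all test functions $\varphi$, then $\norm{e^{\lambda\Phi}v}_{L^2}\le C\Gamma$.
\end{proposition}

Since $\sigma>1/2$, the codimension is $o(\lambda^n)$. We begin by turning silence into a bound with the sharp exponent.

\begin{lemma}\label{lem_rescale}
Let $I\subset\R$ be a compact interval and let $K\subset M$ be compact. If all the points of $I\times K$ are silent and $\varepsilon>0$, then for most $u$,
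\[
\norm{U_\lambda(t+is)}_{L^2(K)}\le\exp\Big(\frac\lambda2\big(s^2-\dist(t,\R\setminus I)^2+\varepsilon\big)\Big),
\qquad t\in\R,\ |s|\le1.
\]
\end{lemma}

\begin{proof}
By compactness there is $\delta>0$ such that, for each fixed $k>1$ and most $u$,
\[
\norm{U_{k\lambda}(t')}_{L^2(K)}\le e^{-\delta k\lambda},\qquad t'\in I.
\]
Put $\lambda'=k\lambda/(k-1)$. Then $1/\lambda=1/\lambda'+1/(k\lambda)$, and so
\[
U_\lambda(z)=\Big(\frac{\lambda'}{2\pi}\Big)^{1/2}\int_\R e^{-\lambda'(z-t')^2/2}U_{k\lambda}(t')\,dt'.
\]
Using (\ref{trivial}) outside $I$, we get
\[
\norm{U_\lambda(t+is)}_{L^2(K)}\le e^{\lambda's^2/2}\big(e^{-\delta k\lambda}+e^{-\lambda\dist(t,\R\setminus I)^2/2}\big).
\]
It suffices to choose $k$ so that $\delta k\ge|I|^2$ and $1/(k-1)\le\varepsilon/2$.
\end{proof}

\begin{lemma}\label{lem_gain}
Let $t_0\in\R$, and let $\rho\ge0$ be a continuous function near $x_0\in M$. Suppose that $(t,x)$ is silent whenever $x$ is near $x_0$ and $|t-t_0|<\rho(x)$. Put
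\[
\Phi_0(s,x):=(\rho(x)^2-s^2)/2,\qquad y_0:=(0,x_0).
\]
Suppose that there is a Carleman weight $\Phi$ at $y_0$ such that $\Phi(y_0)=\Phi_0(y_0)$, and $\Phi<\Phi_0$ in a punctured neighborhood of $y_0$. Then there are $b,c>0$ such that, for most $u$,
\[
\norm{U_\lambda(z)}_{L^2(B(x_0,b))}\le e^{-\lambda(\rho(x_0)^2/2+c)},\qquad|z-t_0|\le b.
\]
\end{lemma}

\begin{proof}
Let $v(s,x)=U_\lambda(t_0+is)(x)$, let $y=(s,x)$ be near $y_0$, and let $\varepsilon>0$. Then $y$ has a neighborhood $W$ such that
\[
\norm v_{L^2(W)}\le e^{\lambda(\varepsilon-\Phi_0(y))}
\]
for most $u$. This follows from Lemma \ref{lem_rescale} if $\rho(x)>0$, and from (\ref{trivial}) if $\rho(x)=0$. As $q\ge0$, the Caccioppoli inequality gives the same bound for $\nabla v$, up to a constant factor, in a smaller neighborhood.

Let $\chi\in C_0^\infty(B)$ have small support and equal $1$ near $y_0$. We have $\Phi<\Phi_0$ on $\supp\nabla\chi$. Covering this set with finitely many neighborhoods as above, we find $c_0>0$ such that, for most $u$,
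\[
\norm{e^{\lambda\Phi}(|v|+|\nabla v|)}_{L^2(\supp\nabla\chi)}\le e^{-3c_0\lambda}.
\]
Since $\fa(v,\chi\varphi)=0$, we have
\[
\fa(\chi v,\varphi)=\int\nabla\chi\cdot(v\nabla\bar\varphi-\bar\varphi\nabla v)\,\mu\,ds\,dV_g .
\]
The map $u\mapsto\chi v$ is linear, so $\chi v\in\mathcal K_\lambda$ for most $u$. Proposition \ref{prop_carleman} gives $\norm{e^{\lambda\Phi}\chi v}\le Ce^{-3c_0\lambda}$. Hence there is a neighborhood $W_0$ of $y_0$ such that, for most $u$,
\begin{equation}\label{segment}
\norm v_{L^2(W_0)}\le e^{-\lambda(\Phi_0(y_0)+c_0)}.
\end{equation}

It remains to pass from a segment to a disc. If $F$ is holomorphic with values in a Hilbert space and $\norm F\le A$ for $|z|\le2b$, then
\begin{equation}\label{two_const}
\sup_{|z|\le b}\norm{F(z)}\le CA^{1-\vartheta}\Big(\frac1b\int_{-b}^b\norm{F(is)}^2ds\Big)^{\vartheta/2},
\end{equation}
where $C$ and $\vartheta\in(0,1)$ are absolute. Indeed, after scaling to $b=1$, interpolation with the Cauchy bound for $F'$ gives a pointwise bound on the segment. One then applies the two constants theorem to $\log\norm F$ in the slit disc.

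We take $F(z)=U_\lambda(t_0+z)|_{B(x_0,b)}$. If $b$ is small, then Lemma \ref{lem_rescale} or (\ref{trivial}) allows $A=e^{-\lambda(\Phi_0(y_0)-\vartheta c_0/2)}$ for most $u$. Now (\ref{segment}) and (\ref{two_const}) give the claim with $c=\vartheta c_0/3$.
\end{proof}

\begin{lemma}\label{lem_local}
Let $\theta$ and $f$ be real smooth functions near $t_1\in\R$ and $x_0\in M$, respectively, such that
\[
\theta(t_1)=f(x_0)=0,\qquad|\theta'(t_1)|<|\nabla f(x_0)|.
\]
If all $(t,x)$ near $(t_1,x_0)$ with $\theta(t)+f(x)<0$ are silent, then $(t_1,x_0)$ is silent.
\end{lemma}

\begin{proof}
Suppose first that $\theta'(t_1)=0$. Then $\theta(t)\le C_0(t-t_1)^2$ near $t_1$ for some $C_0>0$. We take $t_0=t_1$, $\rho^2=\max(-f,0)/C_0$ and
\[
\Phi=\psi+\beta\psi^2,\qquad\psi(s,x)=-\frac{f(x)}{8C_0}-2s^2-d(x,x_0)^2 .
\]
Since $\nabla\psi(y_0)\ne0$, condition (\ref{weight}) holds for large $\beta$. Near $y_0$ we have $\Phi\le\max(2\psi,\psi/2)$, and this is less than $\Phi_0$ except at $y_0$. As $\rho(x_0)=0$, Lemma \ref{lem_gain} says that $(t_1,x_0)$ is silent.

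Suppose next that $\theta'(t_1)>0$. The case of a negative derivative is symmetric. Near $(t_1,x_0)$ the set $\{\theta+f<0\}$ has the form $\{t<h(x)\}$, where $h$ is smooth, $h(x_0)=t_1$ and $|\nabla h(x_0)|>1$. For small $\ell\in(0,1/4)$, put $t_0=t_1-\ell$ and $\rho=h-t_0$. At $y_0$ we have
\[
\nabla\Phi_0=\ell\nabla h,\qquad\Hess\Phi_0=dh\otimes dh+\ell\Hess h-ds^2 .
\]
The left-hand side of (\ref{weight}) for $\Phi_0$ is therefore at least $|\nabla h(x_0)|^2-1-C\ell$. We fix $\ell$ so small that this is positive and that the hypothesis applies near $[t_1-4\ell,t_1]\times\{x_0\}$. Then Lemma \ref{lem_gain} applies with
\[
\Phi=\Phi_0-\beta(s^2+d(x,x_0)^2)
\]
for small $\beta>0$. Put
\[
F(z):=e^{\lambda(t_1-z)^2/2}U_\lambda(z).
\]
After decreasing $b$, we may assume that $b<\ell/2$ and that, for most $u$,
\[
\norm{F(z)}_{L^2(B(x_0,b))}\le e^{-c\lambda/2},\qquad|z-t_0|\le b.
\]

Let $\varepsilon\in(0,\ell)$. There is a closed ball $K\subset B(x_0,b)$ centered at $x_0$ such that the points of $[t_1-4\ell,t_1-\varepsilon]\times K$ are silent. Lemma \ref{lem_rescale} gives, for most $u$,
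\[
\norm{F(z)}_{L^2(K)}\le e^{\varepsilon\lambda},\qquad|z-t_0|\le\ell.
\]
By the three circles theorem,
\[
\log\norm{F(z)}_{L^2(K)}\le\lambda\big(\varepsilon-c_1(\ell-|z-t_0|)\big),\qquad b\le|z-t_0|\le\ell,
\]
where $c_1>0$ does not depend on $\varepsilon$.

Let $a>0$ be small and let $z_1=t_1-a$. The last estimate and (\ref{trivial}) give
\[
\frac1\lambda\log\norm{U_\lambda(z)}_{L^2(K)}\le
\begin{cases}
\varepsilon-c_1a/2+8a^2,&|z-z_1|\le a/2,\\
8a^2,&|z-z_1|\le4a.
\end{cases}
\]
Using the three circles theorem once more, we get
\[
\frac1\lambda\log\norm{U_\lambda(z)}_{L^2(K)}\le\frac13\Big(\varepsilon-\frac{c_1a}2\Big)+8a^2,\qquad|z-z_1|\le2a.
\]
The right-hand side is negative if we choose first $a$ and then $\varepsilon$ small. The disc $|z-z_1|<2a$ contains $t_1$, so $(t_1,x_0)$ is silent.
\end{proof}

\begin{lemma}\label{lem_global}
Each point $(t,x)$ with $|t|+d(x,V)<T$ is silent.
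\end{lemma}

\begin{proof}
Let $Z$ be the closed set of points that are not silent. If the claim fails, then for some $p\in V$ and $\eta>0$ the minimum over $Z$ of
\[
\Psi(t,x):=\sqrt{t^2+\eta^2}+(1+\eta)d(x,p)
\]
is less than $T$. Let the minimum be attained at $(t_1,x_0)$. Then $|t_1|<T$, and so $x_0\notin V$.

Choose $p'\ne x_0$ close to $x_0$ on a shortest geodesic from $p$ to $x_0$. The function $\tilde d(x)=d(x,p')+d(p',p)$ is smooth near $x_0$ and has unit gradient there. Moreover, $\tilde d\ge d(\cdot,p)$, with equality at $x_0$. Thus the points that satisfy
\[
\sqrt{t^2+\eta^2}+(1+\eta)\tilde d(x)<\Psi(t_1,x_0)
\]
are silent. Lemma \ref{lem_local} shows that $(t_1,x_0)\notin Z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_uc}]
By Lemma \ref{lem_global} and compactness, there is $\delta>0$ such that $\norm{U_\lambda(z)}_{L^2(K)}\le e^{-\delta\lambda}$ for $|z|\le2\delta$ and most $u$. Put
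\[
\Theta_\tau(\omega):=\Big(\frac\tau{2\pi}\Big)^{1/2}\int_{-\delta}^\delta e^{-\tau(s-\omega/\tau)^2/2}ds .
\]
Then $0\le\Theta_\tau\le1$, and $\Theta_\tau\to1$ uniformly on $[0,\delta\tau/2]$ as $\tau\to\infty$. By the spectral theorem,
\[
G_\lambda\Theta_\tau(\sqrt H)u
=\Big(\frac\tau{2\pi}\Big)^{1/2}\int\!\!\int_{-\delta}^\delta\gamma(t)e^{-\tau s^2/2}U_\tau(t/\lambda+is)\,ds\,dt .
\]
Let $\eta>0$. Fix $k$ so that $|G|\le\eta/2$ on $[\delta k/2,\infty)$, and take $\tau=k\lambda$. For most $u$, the function above is exponentially small in $L^2(K)$. For large $\lambda$, the operator $G_\lambda(1-\Theta_\tau(\sqrt H))$ has norm at most $\eta/2$. Hence
\[
\norm{1_KG_\lambda u}\le\eta\qquad\text{for most }u.
\]

It follows that only $o(\lambda^n)$ singular values of $1_KG_\lambda\Pi_\N$ exceed $\eta$. Each of them is also bounded by the corresponding singular value of $G_\lambda$, and so are the remaining ones. We apply Lemma \ref{lem_weyl} with $E=M$ and $F=\min(\eta,|G|)$, and obtain
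\[
\limsup_{\lambda\to\infty}\lambda^{-n}\norm{1_KG_\lambda\Pi_\N}_{HS}^2
\le(2\pi)^{-n}\vol(M)\int_{\R^n}\min(\eta,|G(|\xi|)|)^2d\xi .
\]
The right-hand side tends to zero with $\eta$.
\end{proof}

\appendix
\section{The Carleman estimate}

Here we prove Proposition \ref{prop_carleman}. We work in coordinates $y\in\R^{n+1}$ near $y_0$ and use Lebesgue measure. We absorb the Riemannian volume element into $\mu$, and write $a=(a^{jk})$ for the inverse metric, viewed as a bilinear form. Away from $y_0$ we modify the coefficients so that $a$ is smooth, elliptic and constant outside a compact set, $\mu^{\pm1}$ are bounded, and $\Phi$, $\mu-1$ and $q$ have compact support. Then $\mu-1\in H^\sigma(\R^{n+1})$ and $q\in L^1(\R^{n+1})$.

We write
\begin{gather*}
Df:=(\nabla f,\lambda f),\qquad A:=(\lambda^2-\Delta)^{1/2},\qquad\norm f_*:=\norm{A^{-1}f},
\\
Pf:=-e^{\lambda\Phi}\p_j\big(a^{jk}\p_k(e^{-\lambda\Phi}f)\big),\qquad
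\norm f_X^2:=\lambda\norm f^2+\norm{Pf}_*^2 .
\end{gather*}
Thus $\norm\cdot_*$ is dual to the norm $\norm{Df}$, and
\[
\pair{Pf,\psi}=\int a(\nabla f-\lambda f\nabla\Phi,\nabla\bar\psi+\lambda\bar\psi\nabla\Phi)\,dy .
\]

H\"ormander's Carleman estimate \cite[Ch. 28]{Ho} says that, under (\ref{weight}), there is a ball $B'$ centered at $y_0$ such that
\[
\lambda^{1/2}\norm{Df}\le C\norm{Pf}
\]
for large $\lambda$ and all $f\in H^2$ supported in $B'$. We may assume that $\nabla\Phi\ne0$ on $\overline{B'}$. Let $B$ be a smaller concentric ball. Then
\begin{equation}\label{smooth_carleman}
\norm f_X\le C\norm{Pf}_*,\qquad f\in\Q_B .
\end{equation}
To see this, apply H\"ormander's estimate to $\chi A^{-1}f$, where $\chi\in C_0^\infty(B')$ equals $1$ near $\overline B$. By the semiclassical calculus, $(1-\chi)A^{-1}f=O(\lambda^{-\infty})\norm f$ in $H^2$, and $[P,A^{-1}]$ is bounded on $L^2$ uniformly in $\lambda$. So $\lambda^{1/2}\norm f\le C\norm{Pf}_*+C\norm f$, and the last term can be absorbed.

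Let $m^2$ be the standard mollification of $\mu$ at the scale $1/\lambda$, with $m>0$. Put
\[
b:=|\mu/m^2-1|+\lambda^{-1}|\nabla m|,\qquad\tilde q:=q\mu/m^2 .
\]
The functions $m^{\pm1}$ are bounded uniformly in $\lambda$, and
\begin{equation}\label{b}
\norm b_{L^\infty}\le C,\qquad\norm b_{L^2}\le C\lambda^{-\sigma}.
\end{equation}
We define the forms
\[
\fb(f,\psi):=\fa(e^{-\lambda\Phi}m^{-1}f,\ e^{\lambda\Phi}m^{-1}\psi),\qquad
\fe(f,\psi):=\fb(f,\psi)-\pair{Pf,\psi}.
\]
The product rule gives
\begin{equation}\label{error}
\Big|\fe(f,\psi)-\int\tilde qf\bar\psi\,dy\Big|\le C\int b\,|Df||D\psi|\,dy .
\end{equation}
With the notation
\[
\norm f_\Q:=\norm{Df}+\norm{q^{1/2}f},\qquad[f]:=\norm{bDf}+\norm{q^{1/2}f},
\]
we have in particular
\begin{equation}\label{error2}
|\fe(f,\psi)|\le C\min\big([f]\,\norm\psi_\Q,\ \norm f_\Q\,[\psi]\big).
\end{equation}

Moreover, $\operatorname{Re}\fb(f,f)\ge c\norm f_\Q^2-C\lambda^2\norm f^2$. So we may fix $L>1$, independent of $\lambda$, such that
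\begin{equation}\label{coercive}
\operatorname{Re}\fb(f,f)\ge\tfrac c2\norm f_\Q^2
\qquad\text{if }\hat f=0\text{ for }|\xi|<L\lambda .
\end{equation}
Let $S$ be the Fourier multiplier with symbol $\chi_0(\xi/(L\lambda))$, where $\chi_0$ is smooth, $0\le\chi_0\le1$, $\chi_0=1$ for $|\xi|\le1$ and $\chi_0=0$ for $|\xi|\ge2$. Put $R:=1-S$. For a smooth function $h$ with bounded derivatives, Schur's test shows that $\lambda[h,S]$ and $[h,S]\p_j$ are uniformly bounded on $L^2$. Hence
\begin{equation}\label{commutator}
\norm{[P,R]f}_*\le C\norm f .
\end{equation}

\begin{lemma}\label{lem_pointwise}
For $f\in\Q_B$, $y\in\R^{n+1}$ and $j=1,2$,
\[
|DS^jf(y)|^2\le C\lambda^{n+1}\log\lambda\,\norm f_X^2 .
\]
\end{lemma}

\begin{proof}
Let $\chi=\chi_0(\lambda^{1/2}(\cdot-y))$. The kernel of $S^j$ is a Schwartz function at the scale $1/\lambda$, so $(1-\chi)f$ contributes only $O(\lambda^{-\infty})\norm f$. We may assume that $y\in B'$, since otherwise $\chi f=0$.

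Let $P_y$ be the operator obtained by freezing $a$ and $\nabla\Phi$ at $y$ in the form $\pair{Pf,\psi}$. On $\supp\chi$ these coefficients vary by $O(\lambda^{-1/2})$, and $|\nabla\chi|\le C\lambda^{1/2}$. Therefore
\[
\norm{P_y(\chi f)}_*\le C\norm{Pf}_*+C\lambda^{-1/2}\norm{Df}.
\]
Ellipticity gives $\norm{Df}\le C\lambda\norm f+C\norm{Pf}_*$. Thus
\[
\lambda^{1/2}\norm{\chi f}+\norm{P_y(\chi f)}_*\le C\norm f_X .
\]

The symbol of $P_y$ is
\[
p(\xi)=a(\xi+i\lambda\nabla\Phi,\xi+i\lambda\nabla\Phi)|_y .
\]
In linear coordinates where $a(y)$ is the identity, its zero set $\Sigma$ is a sphere of codimension two and of radius comparable to $\lambda$. Moreover, $|p(\xi)|\ge c\lambda\dist(\xi,\Sigma)$. For $r\le C\lambda$, the $r$-neighborhood of $\Sigma$ has volume at most $C\lambda^{n-1}r^2$. The Fourier inversion formula and the Cauchy--Schwarz inequality now give
\begin{align*}
|DS^j(\chi f)(y)|^2
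&\le C\lambda^2\norm f_X^2\int_{|\xi|\le2L\lambda}\frac{d\xi}{\lambda+\dist(\xi,\Sigma)^2}
\\&\le C\lambda^{n+1}\log\lambda\,\norm f_X^2 .\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem_count}
Let $\eta>0$. For large $\lambda$ there is a subspace of $\Q_B$, of codimension at most $C_\eta\lambda^{n+1-2\sigma}\log\lambda$, on which
\begin{equation}\label{conditions}
[Sf]+[S^2f]\le\eta\norm f_X,\qquad\norm{S(\tilde qf)}\le\lambda\norm{\tilde q^{1/2}f}.
\end{equation}
\end{lemma}

\begin{proof}
Let $(f_i)$ be an orthonormal system in $(\Q_B,\norm\cdot_X)$. By Lemma \ref{lem_pointwise} and Bessel's inequality,
\[
\sum_i|DS^jf_i(y)|^2\le C\lambda^{n+1}\log\lambda .
\]
Consider the operator
\[
f\mapsto(bDS^jf,\ q^{1/2}S^jf)_{j=1,2}
\]
from the completion of $(\Q_B,\norm\cdot_X)$ to $L^2$. By (\ref{b}), the square of its Hilbert--Schmidt norm is at most
\[
C\lambda^{n+1}\log\lambda\,\big(\norm b_{L^2}^2+\lambda^{-2}\norm q_{L^1}\big)\le C\lambda^{n+1-2\sigma}\log\lambda .
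\]
So at most $C\eta^{-2}\lambda^{n+1-2\sigma}\log\lambda$ of its singular values exceed $\eta/2$. The first inequality in (\ref{conditions}) holds if $f$ is orthogonal to the corresponding singular vectors.

The operator $h\mapsto S(\tilde q^{1/2}h)$ on $L^2$ has squared Hilbert--Schmidt norm at most $C\lambda^{n+1}$. So at most $C\lambda^{n-1}$ of its singular values exceed $\lambda$. The second inequality holds if $\tilde q^{1/2}f$ is orthogonal to the corresponding singular vectors. Finally, $n-1\le n+1-2\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_carleman}]
Let $\mathcal K_\lambda$ consist of those $v$ for which $f:=e^{\lambda\Phi}mv$ belongs to the subspace in Lemma \ref{lem_count}. We choose $\eta$ at the end, and the constants below do not depend on it. The hypothesis on $v$ gives
\begin{equation}\label{data}
|\fb(f,\psi)|\le C\Gamma\norm{D\psi}\qquad\text{whenever }\norm\psi_\Q<\infty .
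\end{equation}

We first estimate the high frequencies. Put $E:=\norm{Rf}_\Q$. This is finite, since $Sf$ is bounded and $q\in L^1$. We have $SRf=Sf-S^2f$ and $R^2f=Rf-SRf$. So (\ref{conditions}) gives
\[
[SRf]\le\eta\norm f_X,\qquad\norm{DR^2f}\le E,\qquad\norm{R^2f}_\Q\le E+\eta\norm f_X .
\]
Moreover,
\[
\fb(Rf,Rf)=\fb(f,R^2f)+\pair{[P,R]f,Rf}+\fe(Rf,SRf)-\fe(Sf,R^2f).
\]
We apply (\ref{coercive}) on the left, and (\ref{data}), (\ref{commutator}) and (\ref{error2}) on the right. This gives
\[
E^2\le C(\Gamma+\norm f+\eta\norm f_X)E+C\eta^2\norm f_X^2 ,
\]
and therefore
\begin{equation}\label{high}
E\le C(\Gamma+\norm f+\eta\norm f_X).
\end{equation}

Next we estimate $Pf$. For $\psi\in C_0^\infty$ we have
\[
\pair{Pf,\psi}=\pair{RPf,\psi}+\fb(f,S\psi)-\fe(f,S\psi).
\]
By (\ref{commutator}), $\norm{RPf}_*\le CE+C\norm f$. By (\ref{data}), the second term is bounded by $C\Gamma\norm{D\psi}$. By (\ref{error}) and the second inequality in (\ref{conditions}),
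\[
|\fe(f,S\psi)|\le C\norm{bDf}\,\norm{D\psi}+\norm{S(\tilde qf)}\,\norm\psi\le C[f]\,\norm{D\psi}.
\]
Here $[f]\le[Sf]+[Rf]\le\eta\norm f_X+CE$. Combining these bounds with (\ref{high}) and (\ref{smooth_carleman}), we obtain
\[
\norm f_X\le C\norm{Pf}_*\le C(\Gamma+\norm f+\eta\norm f_X).
\]
As $\norm f\le\lambda^{-1/2}\norm f_X$, the last two terms can be absorbed when $\eta$ is small and $\lambda$ is large. Hence $\norm{e^{\lambda\Phi}v}\le C\norm f_X\le C\Gamma$.
\end{proof}

\end{document}
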